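# Complexity, support varieties and the Balmer spectrum for all classical Lie superalgebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite-dimensional module over an arbitrary classical Lie superalgebra (semisimple over the even part), we construct a support variety whose dimension is the complexity of the module. This answers a question of Boe, Kujawa and Nakano. In the same generality we classify the thick tensor ideals of the derived and stable categories and compute their Balmer spectra. We deduce the conjectured formula for $z$-complexity for all modules over $\mathfrak{gl}(m|n)$, $\mathfrak{osp}(m|2n)$ and the exceptional Lie superalgebras.

## 1. Introduction

Let $\mathfrak g=\mathfrak g_0\oplus V$ be a complex Lie superalgebra that is classical in the sense of [BKN2]. Thus $\mathfrak g_0=\operatorname{Lie}G$ for a connected reductive group $G$ acting compatibly on the odd part $V$. We do not assume that $\mathfrak g$ is simple.

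Let $\mathcal F$ be the category of finite-dimensional $(\mathfrak g,G)$-supermodules with even morphisms, and let $\mathcal D=D^b(\mathcal F)$. Projectives and injectives in $\mathcal F$ coincide [BKN2].

The *rate of growth* of a sequence $a_n$ is the least integer $c\ge0$ with $a_n=O(n^{c-1})$. Let $P_\bullet$ be the minimal projective resolution of $M$. The *complexity* $c(M)$ is the rate of growth of $\dim P_n$. The *$z$-complexity* $z(M)$ is the rate of growth of the number of indecomposable summands of $P_n$.

### 1.1. What was known

**Complexity.** Boe, Kujawa and Nakano proved that $c(M)\le\dim V$, and asked for a support variety of dimension $c(M)$ [BKN2, (4.3)]. They found one for blocks with finitely many simples [BKN2] and for the subalgebras $\mathfrak g_0\oplus\mathfrak g_{\pm1}$ in Type I [BKN3]. Otherwise $c$ and $z$ have been computed for particular modules:

- simple and Kac modules of $\mathfrak{gl}(m|n)$ [BKN3];
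- simple modules of $\mathfrak{osp}(2|2n)$, $\mathfrak{osp}(k|2)$ and the exceptional algebras, and Kac modules of $\mathfrak{osp}(2|2n)$ [ET];
- thick Kac modules of $\mathfrak p(n)$ [BK].

In all these cases
$$z(M)=\dim\mathcal V_{\mathfrak f}(M),\qquad c(M)=\dim X_M+\dim\mathcal V_{(\mathfrak g,\mathfrak g_0)}(M).\tag{1}$$
Here $\mathcal V_{\mathfrak f}$ is the rank variety over the detecting subalgebra, $X_M$ is the associated variety of [DS], and $\mathcal V_{(\mathfrak g,\mathfrak g_0)}$ is the cohomological support variety of [BKN1]. The formulas (1) are conjectured in [BK] for all modules over stable classical $\mathfrak g$.

**Tensor ideals.** The Balmer spectrum of the stable category was computed for $\mathfrak{gl}(m|n)$ in [BKN4]. Hamil and Nakano [HN] treated further algebras of type A. Their general result assumes a suitable splitting subalgebra and a realization property for supports. A general projectivity criterion has been announced by Pevtsova, Serganova and Sherman; see [SSV].

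### 1.2. New results

Fix a Borel subgroup $B=TU$ of $G$, with Lie algebra $\mathfrak b=\mathfrak t\oplus\mathfrak n$, Weyl group $W$ and positive roots $\Phi^+$. Let $E(\lambda)$ be the simple $G$-module of highest weight $\lambda$. Put $R=\mathbb C[V]$, $x^2=\frac12[x,x]$, and
$$\mathcal X=\{x\in V: x^2\in\mathfrak t\}.$$
For $x\in\mathcal X$, let $DS_xM$ be the cohomology of $x$ on $M^{x^2}=\ker(x^2|_M)$. This is the Duflo–Serganova functor [DS, GHSS], and it extends to $\mathcal D$ (§2). Define
$$\operatorname{supp}M=\{x\in\mathcal X:DS_xM\ne0\}.$$

A *saturated cone* is a closed $\mathbb C^\times$-stable subset $Y\subseteq\mathcal X$ with $GY\cap\mathcal X=Y$. Let $\mathcal P$ be the set of nonempty saturated cones that are not the union of two smaller ones. Its closed subsets are the sets $\{Y'\in\mathcal P:Y'\subseteq Y\}$, with $Y$ a saturated cone.

**Theorem A.** *Let $\mathfrak g$ be any classical Lie superalgebra.*

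1. *The supports of objects of $\mathcal D$ are exactly the saturated cones.*
2. *$M$ lies in the thick tensor ideal generated by $N$ if and only if $\operatorname{supp}M\subseteq\operatorname{supp}N$.*
3. *The thick tensor ideals of $\mathcal D$ correspond bijectively to the specialization-closed subsets of $\mathcal P$, and $\operatorname{Spc}\mathcal D\cong\mathcal P$. The same holds for the stable category of $\mathcal F$, with the point $\{0\}$ deleted from $\mathcal P$.*

The algebra $A=R^U$ is finitely generated [Gr], and it is graded by degree and weight. Let $A(M)$ be its image in $\mathbb C[\operatorname{supp}M]$. Put
$$\mathcal Z(M)=\operatorname{Spec}A(M),\qquad \mathcal C(M)=\operatorname{Spec}\bigoplus_\lambda A(M)_\lambda\otimes E(\lambda),$$
where the $E(\lambda)$ are multiplied by the Cartan product. Thus $\mathcal Z(M)$ is a closed cone in $V/\!/U$. Likewise $\mathcal C(M)$ is a closed $G$-stable cone in $\operatorname{Spec}\bigoplus_\lambda A_\lambda\otimes E(\lambda)$, which is Popov's horospherical contraction of $V$ [Po].

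Let $Z$ be an irreducible component of a saturated cone, and let $L_Z\subseteq G$ be the centralizer of $\{x^2:x\in Z\}$. This Levi subgroup preserves $Z$. Put $A_Z=\mathbb C[Z]^{U\cap L_Z}$. For a weight-graded algebra $A'$, put
$$\varepsilon(A')=\#\{\alpha\in\Phi^+:\langle\lambda,\alpha^\vee\rangle\ne0\text{ for some weight }\lambda\text{ of }A'\}.$$

**Theorem B.** *For any classical $\mathfrak g$ and any nonzero $M\in\mathcal F$,*
$$c(M)=\dim\mathcal C(M)=\max_Z\big(\dim A_Z+\varepsilon(A_Z)\big),\qquad z(M)=\dim\mathcal Z(M)=\max_Z\dim A_Z.$$
*Here $Z$ runs over the components of $\operatorname{supp}M$, and $\dim A_Z$ is the Krull dimension.*

*Both $\mathcal C$ and $\mathcal Z$ take direct sums to unions and tensor products to intersections. In a short exact sequence, the variety of each term lies in the union of the other two.*

For the algebras in part 2 below, choose a maximal set $\beta_1,\dots,\beta_r$ of linearly independent, mutually orthogonal isotropic roots. The odd part of the detecting subalgebra is $\mathfrak f_1=\bigoplus_i\mathfrak g_{\pm\beta_i}$, and its rank variety is $\mathcal V_{\mathfrak f}(M)=\operatorname{supp}M\cap\mathfrak f_1$.

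**Theorem C.** *Let $0\ne M\in\mathcal F$.*

1. *If $\mathfrak g$ has a nondegenerate even supersymmetric invariant form, then*
$$c(M)=\dim\{x\in V: x^2\text{ is a semisimple element of }\mathfrak b,\ DS_xM\neq0\}.$$
2. *If $\mathfrak g$ is $\mathfrak{gl}(m|n)$, $\mathfrak{sl}(m|n)$ with $m\ne n$, $\mathfrak{osp}(m|2n)$, $D(2,1;\alpha)$, $G(3)$ or $F(4)$, then*
$$z(M)=\dim\mathcal V_{\mathfrak f}(M),\qquad c(M)=\max_\Sigma\big(\dim\Sigma+\varepsilon(\mathbb C[\Sigma])\big),$$
*where $\Sigma$ runs over the components of $\mathcal V_{\mathfrak f}(M)$.*

**Corollary D.** *A simple $\mathfrak{osp}(m|2n)$-module $S$ of atypicality $k$ has $z(S)=2k$ and $c(S)=k(m+2n-2k+1)$. Both formulas in (1) hold for $S$.*

The second formula in (1) cannot hold for all modules. For $\mathfrak{gl}(2|2)$, take the direct sum of a Kac module of atypicality 2 and a simple module of atypicality 1. By [BKN3] the two sides are then 4 and 5. Theorem C gives the correct general formula.

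**Remark.** The results also hold for the category used in [BKN2], where the centre $\mathfrak z$ of $\mathfrak g_0$ may act with non-integral weights. After passing to a finite cover, $G$ is the product of a simply connected group and a torus. Finitely many modules have their central weights in a finitely generated subgroup $\Xi\subset\mathfrak z^*$ containing the characters of this torus. Replace the torus by the one with character group $\Xi$. The new category $\mathcal F$ is the direct factor consisting of modules with central weights in $\Xi$. The set $\mathcal X$, the orbits and the rings $A_Z$ do not change.

**Method.** We compute Ext groups with the cochain complex of $(\mathfrak g,\mathfrak t)$ instead of $(\mathfrak g,\mathfrak g_0)$. This complex contains the Koszul complex of the equations $x^2\in\mathfrak t$, so it localizes to $\mathcal X$, much as in equivariant cohomology. Proposition 3.3 makes this localization uniform in the second argument of Ext. It gives both the realization of supports and the upper bound on complexity.

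## 2. The cochain complex

### 2.1. Supports of complexes

By changing parity in odd degrees, we regard a complex $X$ as a graded supermodule with an odd differential $\partial$ that supercommutes with $\mathfrak g$. Write $\rho$ for the action, and put $\xi(x)=\rho(x)+\partial$. Then $\xi(x)^2=\rho(x^2)$. For $x\in\mathcal X$ define
$$DS_xX=H(X^{x^2},\xi(x)).$$

Short exact sequences give long exact sequences. The functor $DS_x$ kills acyclic complexes that are bounded below, because the top component of a cocycle can repeatedly be removed by a coboundary.

The functor $DS_x$ is also monoidal. Indeed, suppose $x^2$ acts by $t\neq0$ on a summand of $X$ and by $-t$ on a summand of $X'$. Then $\frac1{2t}\xi(x)\otimes1$ contracts their tensor product.

So $DS_x$ is a homological tensor functor on $\mathcal D$. Consequently $\operatorname{supp}$ takes sums to unions and tensor products to intersections, is subadditive on triangles, and satisfies $\operatorname{supp}X^*=\operatorname{supp}X$. It is stable under conjugation within $\mathcal X$. It is stable under scaling because the grading of $X$ can be used to rescale $\partial$.

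On $R\otimes X$ we have the operator $\xi=\sum v_i^*\otimes\rho(v_i)+\partial$, where $v_i$ is a basis of $V$. The complex
$$K(X)=\big((R\otimes X)^G,\xi\big)$$
computes $\operatorname{Ext}^\bullet(\mathbb C,X)$, including both parities [BKN1, Theorem 2.5.1]. In particular, morphisms $\mathbb C\to X$ in $\mathcal D$ are the classes of even degree-zero cocycles $\zeta$. By Yoneda's lemma, $DS_x$ sends such a morphism to the class of $\zeta(x)$.

### 2.2. The complex relative to $\mathfrak t$

Let $e_a$ be a basis of $\mathfrak g_0$ consisting of root vectors and a basis of $\mathfrak t$. Let $\theta^a$ be the dual basis, and write $x^2=\sum q^a(x)e_a$. The identity $[x^2,x]=0$ says that
$$\textstyle\sum_a q^ae_a\ \text{ acts as zero on }R.\tag{2}$$

On $\Lambda(\mathfrak g_0^*)\otimes R\otimes X$ there are three odd operators of total degree one: the Chevalley–Eilenberg differential $d$, the operator $\xi$, and $\iota=\sum q^a\,\partial/\partial\theta^a$. We have $d^2=\iota^2=0$, and $\xi$ anticommutes with both. Cartan's formula gives
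$$d\iota+\iota d=\textstyle\sum q^ae_a+\sum(dq^a)\,\partial/\partial\theta^a,$$
where $e_a$ acts on all three factors. Since $x\mapsto x^2$ is equivariant, the second sum cancels the action on $\Lambda(\mathfrak g_0^*)$. By (2), what remains is $\rho(x^2)=\xi^2$. Hence
$$\delta=d+\xi-\iota\quad\text{satisfies}\quad\delta^2=0.$$

Put $\Lambda=\Lambda((\mathfrak g_0/\mathfrak t)^*)$. We use the subcomplex
$$C(X)=(\Lambda\otimes R\otimes X)^T.$$
It has cup products $C(X)\otimes C(X')\to C(X\otimes X')$ and an action of $W$. For $x\in\mathcal X$, evaluating the component of exterior degree zero at $x$ gives a chain map $\mathrm{ev}_x:C(X)\to X^{x^2}$.

**Lemma 2.1.** *The inclusion $K(X)\to C(X)^W$ is a quasi-isomorphism. In particular $H(K(X))\to H(C(X))$ is injective.*

*Proof.* Filter by total degree minus exterior degree. The filtration is finite in each degree, and its first differential is $d$. Now
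$$H(\mathfrak g_0,\mathfrak t;R\otimes X)=H(\mathfrak g_0,\mathfrak t)\otimes(R\otimes X)^G,\qquad H(\mathfrak g_0,\mathfrak t)^W=H(G/B)^W=\mathbb C.\qquad∎$$

From now on, *homogeneous* refers to both degree and $T$-weight. For a homogeneous ideal $I\subseteq R$, write $IC(X)=(\Lambda\otimes I\otimes X)^T$. This need not be a subcomplex, but
$$\delta(I^{k+1}C)\subseteq I^kC.$$
Let $J$ be the ideal generated by the $q^a$ with $e_a\notin\mathfrak t$, and put $\mathcal O=R/J$. The zero set of $J$ is $\mathcal X$, and $(\Lambda\otimes R,\iota)$ is the Koszul complex on these generators.

## 3. Localization

**Lemma 3.1.** *For a bounded complex $M$, the set $\operatorname{supp}M$ is closed. If a homogeneous $f\in R$ vanishes on it, then $f^a\,\mathrm{id}=[\xi,h]$ for some $a$ and some odd homogeneous $h\in\mathcal O\otimes\operatorname{End}M$.*

*Proof.* The elements $f\in\mathcal O$ with $f\,\mathrm{id}\in[\xi,\mathcal O\otimes\operatorname{End}M]$ form a homogeneous ideal. They vanish on $\operatorname{supp}M$. It suffices to find, for each $x\in\mathcal X$ with $DS_xM=0$, such an $f$ with $f(x)\ne0$.

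There is an odd $h_0$ with $[\xi(x),h_0]=\mathrm{id}$. On $M^{x^2}$ use a contracting homotopy, and on the $t$-eigenspace of $x^2$, for $t\ne0$, use $\xi(x)/2t$. By averaging, we may assume that $h_0$ is fixed by the stabilizer $T_x$.

Let $f_0$ be the product of the weight coordinates that do not vanish at $x$. The orbit $Tx$ is closed in $\{f_0\neq0\}$. Hence $h_0$ extends to an odd $h\in(\mathcal O[f_0^{-1}]\otimes\operatorname{End}M)^T$.

Put $u=[\xi,h]$. By $T$-invariance and (2), $[\xi,u]=[\rho(x^2),h]=0$. By Cayley–Hamilton, $\det(u)\,\mathrm{id}=u\,p(u)=[\xi,h\,p(u)]$ for a polynomial $p$ over $\mathcal O[f_0^{-1}]$. Since $u(x)=\mathrm{id}$, clearing denominators gives the required $f$. ∎

The first half of the next proof follows the nilpotence argument of Hopkins, Neeman and Thomason [Th].

**Proposition 3.2 (nilpotence).** *Let $I\subseteq R$ be a homogeneous ideal. Let $\zeta\in K^0(X)$ be an even cocycle with $DS_x(\zeta)=0$ for every zero $x\in\mathcal X$ of $I$. Then some power $\zeta^{\otimes k}$ is cohomologous in $C(X^{\otimes k})$ to an element of $IC(X^{\otimes k})$.*

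*Proof.* We first show that some $\zeta^{\otimes k}$ is a coboundary in $((R/I'\otimes X^{\otimes k})^T,\xi)$ for $I'=I+J$. If not, choose a homogeneous ideal $I'\supseteq I+J$ maximal among those for which this fails.

Suppose that $I_1I_2\subseteq I'$ for strictly larger homogeneous ideals $I_1,I_2$. Modulo $I'$, suitable powers of $\zeta$ are cohomologous to cocycles with coefficients in $I_1$ and in $I_2$. Their product is zero, a contradiction. So $I'$ is prime.

At every zero $x$ of $I'$, the vector $\zeta(x)$ is in the image of $\xi(x)$. The same therefore holds over the fraction field of $R/I'$. Thus $f\zeta=\xi v$ with $f\ne0$ in $R/I'$, and we may take $f$ and $v$ homogeneous. By maximality, some $\zeta^{\otimes k}$ is cohomologous to an element $f\zeta'$. We have $\xi\zeta'=0$ because $R/I'$ is a domain. Then $\zeta^{\otimes(k+1)}$ is cohomologous to $\zeta\otimes f\zeta'=\xi(v\otimes\zeta')$, again a contradiction.

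Let $C_p$ denote the part of $C$ of exterior degree $p$. We have shown that a power of $\zeta$ is cohomologous to an element of $(I+J)C_0+C_{\ge1}$. Since $JC_0=\iota C_1$, it is cohomologous to a cocycle in $IC_0+C_{\geq1}$. The $(1+\dim\mathfrak g_0)$-th power of this cocycle lies in $IC$. ∎

We need the next result in two settings. Let $H\mapsto H^\natural$ be one of the following functors on graded vector spaces.

- The identity functor, with $\Bbbk=\mathbb C$.
- The functor $H^\natural=\bigoplus_{a\in\mathbb Z}\prod_{\mathcal U}H_{n_j+a}$. Here $(n_j)$ is a sequence of integers, $\prod_{\mathcal U}$ is the ultraproduct over $j$ along a nonprincipal ultrafilter, and $\Bbbk=\prod_{\mathcal U}\mathbb C$.

Fix a bounded complex $M$. Let $P$ be a $\mathfrak g\otimes\Bbbk$-module that is the sum of its $\mathfrak t$-weight spaces, or a bounded complex of such modules. For a graded $T$-equivariant $R$-module $H$, put
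$$\langle H\rangle=\operatorname{Hom}_{\mathfrak t}\big(P,(H\otimes M)^\natural\big),$$
where Hom is taken degree by degree. This functor is exact in $H$ and carries a natural operator $\xi$. The calculation in §2.2 makes $\langle\Lambda\otimes R\rangle$ a complex under $\delta$, since (2) also holds on $R^\natural$. In the first setting, with $P=X^*$, this complex is $C(M\otimes X)$.

**Proposition 3.3 (uniform vanishing).** *Let $\mathfrak a\subseteq R$ be the ideal of $\operatorname{supp}M$. For every $m$ there is a $k$, depending only on $M$ and $m$, such that every cocycle in $\langle\Lambda\otimes\mathfrak a^k\rangle$ is the coboundary of an element of $\langle\Lambda\otimes\mathfrak a^m\rangle$.*

*Proof.* **Step 1.** Let $H$ be a finitely generated graded equivariant $\mathcal O$-module. We claim that there is an $l$, depending only on $H$ and $M$, such that
$$\varphi\in\langle\mathfrak a^lH\rangle,\ \ \xi\varphi=0\quad\Longrightarrow\quad\varphi\in\xi\langle H\rangle.$$

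By (2), the operator $\omega=\sum_{e_a\in\mathfrak t}q^ae_a$ on $H$ is $R$-linear. By $\mathfrak t$-equivariance, $\xi^2=-\omega$ on $\langle H\rangle$. Thus $\varphi\in\langle\ker\omega\cap\mathfrak a^lH\rangle$. By the Artin–Rees lemma we may replace $H$ by $\ker\omega$. So assume $\omega=0$, and hence $\xi^2=0$.

Fix homogeneous generators of $\mathfrak a$, and induct on the number that act non-nilpotently on $H$. If there are none, then $\mathfrak a^lH=0$ for large $l$.

Otherwise let $f$ be one of them, and take $a$ and $h$ from Lemma 3.1. Choose $b$ such that $f$ is injective on $f^bH$, and put $H'=f^{a+b}H$. Then
$$\sigma=hf^{-a}:H'\otimes M\to H\otimes M$$
is well defined, $R$-linear and $T$-equivariant, and $\xi\sigma+\sigma\xi$ is the inclusion. So every cocycle of $\langle H'\rangle$ is a coboundary in $\langle H\rangle$.

By induction some $l$ works for $H/H'$. For this $l$, exactness shows that $\varphi$ is cohomologous to a cocycle of $\langle H'\rangle$. This proves the claim.

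**Step 2.** Fix $p$ and $m$. Let $H$ be the homology of $(\Lambda\otimes\mathfrak a^{m+1},\iota)$ in exterior degree $p$. It is finitely generated and killed by $J$, so Step 1 gives an $l$. By Artin–Rees there is a $k>m$ such that every $\iota$-cycle in $\Lambda^p\otimes\mathfrak a^k$ has its class in $\mathfrak a^lH$.

Let $\varphi=\varphi_p+\varphi_{p+1}+\cdots$ be a cocycle in $\langle\Lambda^{\ge p}\otimes\mathfrak a^k\rangle$. Then $\iota\varphi_p=0$ and $\xi\varphi_p=\iota\varphi_{p+1}$. Apply Step 1 to the class of $\varphi_p$. We obtain $\psi_p,\psi_{p+1}\in\langle\Lambda\otimes\mathfrak a^{m+1}\rangle$, of the indicated exterior degrees, with
$$\iota\psi_p=0,\qquad\varphi_p=\xi\psi_p-\iota\psi_{p+1}.$$
Therefore $\varphi-\delta(\psi_p+\psi_{p+1})$ is a cocycle in $\langle\Lambda^{>p}\otimes\mathfrak a^m\rangle$. Since $m$ was arbitrary and $\Lambda$ is finite-dimensional, descending induction on $p$ finishes the proof. ∎

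## 4. Proof of Theorem A

For $N\in\mathcal D$, complete the evaluation map to a triangle
$$N^*\otimes N\to\mathbb C\xrightarrow{\ \zeta\ }Q.\tag{3}$$
Then $DS_x(\zeta)$ is zero for $x\in\operatorname{supp}N$, and it is an isomorphism for all other $x\in\mathcal X$.

**Part 2.** Necessity is clear. Suppose that $\operatorname{supp}M\subseteq\operatorname{supp}N$. Every $DS_x$ kills the morphism
$$\zeta\otimes\mathrm{coev}:\mathbb C\to Q\otimes\operatorname{End}M.$$
By Proposition 3.2 with $I=0$ and Lemma 2.1, some tensor power of it is zero. Composing with the multiplication of $\operatorname{End}M$ gives $\zeta^{\otimes k}\otimes\mathrm{id}_M=0$. So $M[1]$ is a summand of $\operatorname{Cone}(\zeta^{\otimes k})\otimes M$. By the octahedral axiom, this object lies in the ideal generated by $N$.

**Part 1.** Supports are saturated cones by §2.1 and Lemma 3.1. For the converse we begin with a special case.

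**Lemma 4.1.** *If $\Gamma\subseteq V$ is a closed $G$-stable cone, then $\Gamma\cap\mathcal X$ is a support.*

*Proof.* The modules $I^n=\operatorname{Hom}_{\mathfrak g_0}(U(\mathfrak g),\mathbb C[\Gamma]_n)$ are injective, and
$$\operatorname{Hom}_{\mathfrak g}(N,I^n)=(\mathbb C[\Gamma]_n\otimes N^*)^G.$$
The differential $\xi$ on the right is natural in $N$. It therefore comes from a differential on $I^\bullet$, namely $(\partial\varphi)(u)=\pm\sum v_i^*\varphi(v_iu)$.

The PBW filtration induces a finite filtration on $I^\bullet$ with associated graded $\Lambda(V^*)\otimes\mathbb C[\Gamma]$. Both $\partial$ and $\rho(x)$ shift it by at most one step. Up to sign, they induce contraction with the tautological point $y\in\Gamma$ and with $x$, respectively.

In particular $\operatorname{gr}\partial$ is the Koszul differential of the finitely generated $R$-module $\mathbb C[\Gamma]$, so it is exact in large degrees. Hence $I^\bullet$ is quasi-isomorphic to a bounded truncation $M\subseteq I^\bullet$. By §2.1, $DS_xM=DS_xI^\bullet$.

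If $x\in\mathcal X\setminus\Gamma$, then $\operatorname{gr}\xi(x)$ is the Koszul differential of the section $y\mapsto x\pm y$, which vanishes nowhere on $\Gamma$. It is exact on each eigenspace of $x^2$. So $DS_xM=0$.

If $x\in\Gamma\cap\mathcal X$, evaluation at $x$ gives a map $\operatorname{Hom}_{\mathcal D}(N,M)\to DS_x(N^*)$ that is natural in $N$. For $N=\mathbb C$ it sends $1\in\mathbb C[\Gamma]$ to $1$. By naturality it cannot kill $\mathrm{id}_M$. So $DS_xM\ne0$. ∎

Now let $Y$ be a nonempty saturated cone. By Noetherian induction, assume that all smaller saturated cones are supports. We will cut the unwanted part off a larger support, in the spirit of Carlson's connectedness theorem for finite groups.

Let $\Gamma=\overline{GY}$, and let $\Gamma^\circ$ be the interior of the constructible set $GY$ in $\Gamma$. It is nonempty and stable under $G\times\mathbb C^\times$. The set $Y'=(\Gamma\setminus\Gamma^\circ)\cap\mathcal X$ is a saturated cone, and
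$$\Gamma\cap\mathcal X=Y\cup Y',\qquad Y\cap Y'\subsetneq Y.$$
By Lemma 4.1 and induction, choose $M$ and $N$ with
$$\operatorname{supp}M=Y\cup Y',\qquad\operatorname{supp}N=Y\cap Y'.$$
Form the triangle (3) for $N$.

Let $I,I'\subseteq R$ be the ideals of $Y,Y'$, so that $\mathfrak a=I\cap I'$ is the ideal of $\operatorname{supp}M$. Take $k$ from Proposition 3.3 with $m=1$. By Artin–Rees, choose $r\ge1$ with $I^r\cap I'^{\,r}\subseteq\mathfrak a^k$.

By Proposition 3.2, some $\zeta^{\otimes s}$ is cohomologous to a sum $a+a'$, with
$$a\in I^{r+1}C(Q^{\otimes s}),\qquad a'\in I'^{\,r+1}C(Q^{\otimes s}).$$
Then $\delta a=-\delta a'$ lies in $\mathfrak a^kC(Q^{\otimes s})$. By Proposition 3.3,
$$\mathrm{id}_M\otimes\delta a=\delta b\quad\text{for some}\quad b\in\mathfrak aC(M\otimes M^*\otimes Q^{\otimes s}).$$
So $e=\mathrm{id}_M\otimes a-b$ is a cocycle, which we may take even and of degree zero.

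For $x\in Y$ we have $\mathrm{ev}_x(e)=0$. For $x\in Y'$, the class of $\mathrm{ev}_x(e)$ is $DS_x(\mathrm{id}_M\otimes\zeta^{\otimes s})$. Both properties survive averaging over $W$, because $Y$ and $Y'$ are stable under $N_G(T)$.

By Lemma 2.1 we obtain a morphism $M\to M\otimes Q^{\otimes s}$ in $\mathcal D$. Under $DS_x$ it becomes zero for $x\in Y$ and an isomorphism for $x\in Y'\setminus Y$. Its cone therefore has support exactly $Y$.

**Part 3.** A saturated cone is a finite union of members of $\mathcal P$. So Parts 1 and 2 give the stated bijection, and $\operatorname{supp}$ is a classifying support datum on the Noetherian space $\mathcal P$. By [Ba, Theorem 5.2], $\operatorname{Spc}\mathcal D\cong\mathcal P$.

The stable category is the quotient of $\mathcal D$ by the thick tensor ideal generated by the projective module $\operatorname{Hom}_{\mathfrak g_0}(U(\mathfrak g),\mathbb C)$. This module has support $\{0\}$, by the proof of Lemma 4.1 with $\Gamma=\{0\}$. The last assertion follows. ∎

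## 5. Proof of Theorem B

Since $\operatorname{supp}M^*=\operatorname{supp}M$, we may work with the minimal injective resolution $I^\bullet$ of $M$. Constants $C$ do not depend on $n$ or on the weights and simple modules that vary.

### 5.1. Counting

Put $\Delta(\lambda)=\prod_{\alpha\in\Phi^+}(1+|\langle\lambda,\alpha^\vee\rangle|)$. For dominant $\lambda$ it is comparable to $\dim E(\lambda)$. Let $\chi$ denote either $\Delta$ or the constant function $1$. In both cases $\chi$ is $W$-invariant, and it changes by a bounded factor under a bounded shift of $\lambda$.

For a $G$-module $X$, and for a space $H$ graded by degree and weight, put
$$|X|_\chi=\sum_\lambda\chi(\lambda)[X:E(\lambda)],\qquad h_\chi(H,n)=\sum_\lambda\chi(\lambda)\dim H_{n,\lambda}.$$

Suppose that $E(\lambda)$ occurs in a simple module $S$. Up to parity, the injective hull $I(S)$ is a summand of
$$\operatorname{Hom}_{\mathfrak g_0}(U(\mathfrak g),E(\lambda))\cong\Lambda(V^*)\otimes E(\lambda).$$
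This has two consequences.

- **(a)** $I(S)$, and hence $S$, has at most $2^{\dim V}$ simple $G$-summands. Each is $E(\lambda+\nu)$ for a weight $\nu$ of $\Lambda(V^*)$.
- **(b)** Up to parity, at most $2^{\dim V}$ simple modules contain $E(\lambda)$.

So the two rates of growth to be computed are those of $|I^n|_\Delta$ and $|I^n|_1$.

**Lemma 5.1.** *Let $A'$ be a finitely generated domain, graded by degree and weight, with $A'_0=\mathbb C$. Then $h_1(A',n)$ has rate of growth $\dim A'$, and $h_\Delta(A',n)$ has rate of growth $\dim A'+\varepsilon(A')$.*

*Proof.* The first statement is standard. Weights in degree $n$ have size $O(n)$, which gives the upper bound in the second.

The weights of $A'$ form a monoid. So there is a nonzero homogeneous $f$ whose weight pairs nontrivially with all the coroots counted by $\varepsilon(A')$. For a large fixed $s$, every weight $\lambda$ of $f^{sn}A'_{\le n}$ satisfies $\Delta(\lambda)\ge n^{\varepsilon(A')}$. This space lies in degrees $O(n)$ and has dimension at least $C^{-1}n^{\dim A'}$. The lower bound follows. ∎

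### 5.2. The upper bound

Let $\mathfrak a$ be the ideal of $\operatorname{supp}M$.

**Proposition 5.2.** *There is a $k$ with the following property. For every simple $S$ and every $n$, a cocycle $\varphi\in\operatorname{Hom}_G(S,R_n\otimes M)$ with $\varphi(S^U)\subseteq\mathfrak a^k\otimes M$ is a coboundary.*

*Proof.* Suppose not, and choose a counterexample $(S_j,n_j,\varphi_j)$ for each $k=j$. Fix a nonprincipal ultrafilter $\mathcal U$, and use the second functor $\natural$ of §3.

By (a), for $\mathcal U$-almost all $j$ we have $S_j=\bigoplus_{i=1}^rE(\lambda_j+\nu_i)$, with $r$ and the $\nu_i$ independent of $j$. For each simple root $\alpha$, the sequence $\langle\lambda_j,\alpha^\vee\rangle$ is either constant or tends to infinity along $\mathcal U$. The simple roots of the first kind define a standard parabolic $\mathfrak p=\mathfrak l\oplus\mathfrak u$, with Levi subgroup $L$ and Weyl group $W_L$.

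Let $P\subseteq\prod_{\mathcal U}S_j$ be the sum of the weight spaces of weights $(\lambda_j+\nu)_j$, where $\nu$ runs over the characters of $T$. It is a $\mathfrak g\otimes\Bbbk$-submodule.

For dominant $\mu$, the kernel of the map from the $\mathfrak p$-parabolic Verma module onto $E(\mu)$ is generated by singular vectors of weights $\mu-(\langle\mu,\alpha^\vee\rangle+1)\alpha$. Here $\alpha$ runs over the simple roots outside $\mathfrak l$. For $\mu=\lambda_j+\nu_i$, the distance from these weights to $\mu$ tends to infinity. Hence, as a $\mathfrak g_0$-module,
$$P\cong U(\mathfrak g_0)\otimes_{U(\mathfrak p)}\textstyle\prod_{\mathcal U}S_j^{\mathfrak u}.\tag{4}$$
The dimension of $S_j^{\mathfrak u}$ is constant along $\mathcal U$.

Put $F=R\otimes M$. Shapiro's lemma and the exactness of ultraproducts give
$$H^i\big(\mathfrak g_0,\mathfrak t;\operatorname{Hom}(P,F^\natural_a)\big)=\textstyle\prod_{\mathcal U}H^i\big(\mathfrak p,\mathfrak t;\operatorname{Hom}(S_j^{\mathfrak u},F_{n_j+a})\big).$$
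By Kostant's theorem [Ko], $H^{>0}(\mathfrak u,F)$ has no $\mathfrak l$-constituent with $G$-dominant highest weight. The Hochschild–Serre spectral sequence therefore identifies the right side with
$$H^i(\mathfrak l,\mathfrak t)\otimes\textstyle\prod_{\mathcal U}\operatorname{Hom}_G(S_j,F_{n_j+a}).$$

The group $N_L(T)$ acts componentwise and preserves $P$. This gives an action of $W_L$ on $\langle\Lambda\otimes R\rangle$, compatible with the isomorphisms above. We have $H(\mathfrak l,\mathfrak t)^{W_L}=\mathbb C$. As in Lemma 2.1, restriction to $P$ is therefore a quasi-isomorphism
$$\textstyle\bigoplus_a\prod_{\mathcal U}\operatorname{Hom}_G(S_j,F_{n_j+a})\longrightarrow\langle\Lambda\otimes R\rangle^{W_L}.$$
No $\varphi_j$ is a coboundary, so $\varphi=(\varphi_j)$ is not a coboundary in $\langle\Lambda\otimes R\rangle$.

On the other hand, (4) shows that $P$ is generated over $\mathfrak g_0$ by $\prod_{\mathcal U}S_j^U$. We have $\varphi_j(S_j^U)\subseteq\mathfrak a^j\otimes M$ and $\mathfrak g_0\cdot\mathfrak a^j\subseteq\mathfrak a^{j-1}$. Hence $\varphi\in\langle\mathfrak a^k\rangle$ for every $k$. This contradicts Proposition 3.3. ∎

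Take this $k$, and let $Q$ be the image of $(R\otimes M)^U$ in $R/\mathfrak a^k\otimes M$. Evaluating cocycles on a weight basis of $S^U$ gives
$$\dim\operatorname{Ext}^n(S,M)\le\sum_\lambda[S:E(\lambda)]\dim Q_{n,\lambda}.$$
The left side bounds the multiplicity of $I(S)$ in $I^n$. Summing over $S$ and using (a) and (b), we get
$$|I^n|_\chi\le C\,h_\chi(Q,n).$$

The $A$-module $(R\otimes M)^U$ is finitely generated [Gr], and $Q$ is killed by $(A\cap\mathfrak a)^k$. So $Q$ has a finite filtration whose factors are quotients of shifts of $A(M)$. Also $A(M)$ embeds in $\prod_ZA_Z$. Therefore
$$\operatorname{rate}|I^n|_\chi\le\operatorname{rate}h_\chi(A(M),n)\le\max_Z\operatorname{rate}h_\chi(A_Z,n).\tag{5}$$

### 5.3. The lower bound

**Proposition 5.3.** *Let $\gamma$ be a cocharacter of $T$ with centralizer $L$. Let $Z\subseteq\operatorname{supp}M$ be an irreducible closed $L$-stable cone fixed pointwise by $\gamma$, and put $A'=\mathbb C[Z]^{U\cap L}$. There is an $n_0$ such that $h_\chi(A',n)\le C|I^{n-n_0}|_\chi$ for all $n\ge n_0$.*

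*Proof.* The number $h_\chi(A',n)$ does not depend on the choice of a Borel subgroup of $L$ containing $T$. After conjugating by $W$, we may therefore assume that $\gamma$ is dominant.

Let $Y=\overline{UZ}$. It is $B$-stable and lies in $Z+V_{>0}$, where $V_{>0}$ is the sum of the positive $\gamma$-weight spaces. The projection $Y\to Z$ embeds $A'$ in $\mathbb C[Y]^U$.

Let $0\ne f\in A'$ have weight $\lambda$. By (2), $\lambda(x^2)f(x)=0$ on $Z$. Since $Z$ is irreducible, $\lambda(x^2)=0$ on $Z$. View $\lambda$ as a character of $\mathfrak b$. Then $x^2\in\mathfrak b$ and $\lambda(x^2)=0$ on all of $Y$. The calculation in §2.2, with $\mathfrak b$ in place of $\mathfrak g_0$, shows that $\delta$ is a differential on
$$F_\lambda(X)=\big(\Lambda(\mathfrak n^*)\otimes\mathbb C[Y]\otimes X\otimes\mathbb C_{-\lambda}\big)^T.$$
This complex depends exactly on $X\in\mathcal F$. It has three further properties.

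*(i) The map $f\mapsto f\,\mathrm{id}$ embeds $A'_{n,\lambda}$ in $H^nF_\lambda(M\otimes M^*)$.* The element $f\,\mathrm{id}$ is a cocycle. If it is a coboundary, evaluation at $x\in Z$ shows that $f(x)$ kills $DS_xM\neq0$. So $f=0$.

*(ii) There is an $n_0$ such that $H^nF_\lambda(X)=0$ for all $n\ge n_0$, all $\lambda$ and all projective $X$.* It suffices to take $X=U(\mathfrak g)\otimes_{U(\mathfrak g_0)}E$, with its PBW filtration. The leading part of $\delta$ is the Koszul differential on $\mathbb C[Y]\otimes\Lambda(V)$. This is exact above a degree depending only on $Y$.

*(iii) $\sum_\lambda\chi(\lambda)\dim H^{n_0}F_\lambda(X\otimes M^*)\le C|X|_\chi$ for all $X$.* Filter by polynomial degree, and then filter the $B$-module $\mathbb C[Y]_{\le n_0}\otimes M^*$ with one-dimensional factors. This gives
$$\dim H^{n_0}F_\lambda(X\otimes M^*)\le\sum_\nu\dim H^\bullet(\mathfrak n,X)_{\lambda-\nu},$$
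where $\nu$ runs over a fixed finite multiset of weights. By Kostant's theorem, $H^\bullet(\mathfrak n,E(\mu))$ has the weights $w\cdot\mu$ (dot action), each once. Since $\chi(w\cdot\mu+\nu)\le C\chi(\mu)$, (iii) follows.

Let $X\subseteq I^{n-n_0}$ be the $(n-n_0)$-th cosyzygy of $M$. By (ii) and dimension shifting,
$$H^nF_\lambda(M\otimes M^*)\cong H^{n_0}F_\lambda(X\otimes M^*).$$
Now apply (i) and (iii). ∎

Let $Z$ be a component of a saturated cone, and let $\mathfrak s$ be the span of $\{x^2:x\in Z\}$. For each weight $\nu$ of $V$, the identity $[x^2,x]=0$ gives $\nu(x^2)x_\nu=0$ on $Z$. By irreducibility,
$$Z\subseteq V^{\mathfrak s}.\tag{6}$$

Choose $\gamma$ orthogonal to exactly those weights of $\mathfrak g$ that vanish on $\mathfrak s$. Proposition 5.3 then applies to each component of $\operatorname{supp}M$, with $L=L_Z$. So both inequalities in (5) are equalities.

Now $h_1(A(M),n)$ is the Hilbert function of $\mathcal Z(M)$, and $h_\Delta(A(M),n)$ is comparable to that of $\mathcal C(M)$. Together with Lemma 5.1, this proves the dimension formulas in Theorem B.

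### 5.4. The tensor product property

The assertions about sums and exact sequences follow from those for $\operatorname{supp}$. For a saturated cone $Y$, let $\mathcal Z(Y)$ be the closure of its image in $V/\!/U$. We must show that
$$\mathcal Z(Y_1)\cap\mathcal Z(Y_2)\subseteq\mathcal Z(Y_1\cap Y_2).$$

Let $E=\bigoplus E(\varpi)$, with $\varpi$ running over generators of the monoid of dominant weights. Let $e\in E$ be the sum of highest weight vectors. Then $\overline{Ge}=\operatorname{Spec}\mathbb C[G]^U$. The quotient of $V\times\overline{Ge}$ by $G$ is a map $\pi:V\times\overline{Ge}\to V/\!/U$, and $\pi(x,e)$ is the image of $x$ [Gr].

Choose a maximal compact subgroup $G_c$ containing the compact form of $T$, and invariant Hermitian forms on $V$ and on each $E(\varpi)$. Put
$$\mathcal M=\{v\in V\times\overline{Ge}:\mathfrak g_0v\perp v\}.$$
By the Kempf–Ness theorem (see [Sch]), $\pi|_{\mathcal M}$ is proper and its fibres are $G_c$-orbits.

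Let $Z$ be a component of $Y$, put $L=L_Z$, and define
$$\mathcal M_Z=\{v\in Z\times\overline{Le}:\mathfrak lv\perp v\}.$$
Every $L$-orbit closure in $Z\times\overline{Le}$ meets $\mathcal M_Z$, at a point of least norm. So $\pi(\mathcal M_Z)=\pi(Z\times\overline{Le})$.

By (6), $\mathfrak s$ acts by a character on each coordinate of $v\in Z\times\overline{Le}$ in $V\oplus\bigoplus E(\varpi)$. A root vector $e_\alpha$ outside $\mathfrak l$ changes that character, so $e_\alpha v\perp v$. Hence $\mathcal M_Z\subseteq\mathcal M$, and $\pi(\mathcal M_Z)$ is closed. It follows that $\mathcal Z(Y)=\bigcup_Z\pi(\mathcal M_Z)$.

Now let $p\in\mathcal Z(Y_1)\cap\mathcal Z(Y_2)$. Write $p=\pi(x_i,y_i)$ with $(x_i,y_i)\in\mathcal M_{Z_i}$ and $Z_i$ a component of $Y_i$. The two points are $G_c$-conjugate. By saturation, $L_{Z_1}x_1\subseteq Y_1\cap Y_2$. Since $y_1\in\overline{L_{Z_1}e}$, the point $p$ lies in the closure of $\pi(L_{Z_1}x_1\times\{e\})$. So $p\in\mathcal Z(Y_1\cap Y_2)$.

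The property for $\mathcal C$ follows from the Nullstellensatz, because $(f\otimes v)^k=f^k\otimes v^k$ for $f\in A_\lambda$ and $v\in E(\lambda)$. This completes the proof of Theorem B. ∎

## 6. Proofs of Theorem C and Corollary D

Assume that $\mathfrak g$ has a form $(\ ,\ )$ as in Theorem C. Let $Z$ be a component of $\operatorname{supp}M$. Put $L=L_Z$, $U_L=U\cap L$, $\mathfrak n_L=\mathfrak n\cap\mathfrak l$ and $\mathfrak b_L=\mathfrak b\cap\mathfrak l$. Let $T_0$ be the identity component of the common kernel of the weights of $A_Z$.

Since $U_L$ is unipotent, the fraction field of $A_Z$ is $\mathbb C(Z)^{U_L}$. By Rosenlicht's theorem it separates generic $U_L$-orbits. Thus $T_0x\subseteq U_Lx$ for generic $x\in Z$.

The stabilizer of such an $x$ in $T_0U_L$ maps onto $T_0$, so it contains a $U_L$-conjugate of $T_0$. After moving $x$ in its $U_L$-orbit, we may assume that $T_0$ fixes $x$. Homogeneous generators of $A_Z$ do not vanish at $x$. Hence the image of $\mathfrak l_x\cap\mathfrak b_L$ in $\mathfrak t$ is exactly $\mathfrak t_0$, where $\mathfrak l_x$ is the stabilizer of $x$.

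The form is nondegenerate on $\mathfrak l$ and on $V^{\mathfrak s}$. By invariance, $\mathfrak l_x^\perp=[x,V^{\mathfrak s}]$ inside $\mathfrak l$. For $v\in V^{\mathfrak s}$ we have $[x,[x,v]]=[x^2,v]=0$. Therefore
$$x^2\in\mathfrak l_x^\perp\subseteq\mathfrak l_x.\tag{7}$$

**Part 1.** Let $\alpha\in\Phi^+$ be a root outside $L$. For generic $x$, the number $(\alpha^\vee,x^2)$ is a nonzero multiple of $\alpha(x^2)\neq0$. By (7), $\alpha^\vee\notin\mathfrak t_0$. So $\alpha$ is counted by $\varepsilon(A_Z)$.

Apply Lemma 5.1 for the group $L$ to the Hilbert function of $\mathbb C[Z]$. It shows that $\dim Z-\dim A_Z$ is the number of positive roots of $L$ counted by $\varepsilon(A_Z)$. Therefore
$$\dim A_Z+\varepsilon(A_Z)=\dim Z+\dim U/U_L.$$

The right side is $\dim UZ$. Indeed, suppose $ux'=x$ with $u\in U$, $x,x'\in Z$ and $x$ generic. Then $x'^2=x^2$, so $u$ centralizes $x^2$ and lies in $U_L$.

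Theorem B now gives $c(M)=\dim(U\cdot\operatorname{supp}M)$. The semisimple elements of $\mathfrak b$ are the $U$-conjugates of elements of $\mathfrak t$. So $U\cdot\operatorname{supp}M$ is the set in the statement.

**Part 2.** Suppose $h\in\mathfrak t$ is orthogonal to $\mathfrak t_0$. Then $h$ is orthogonal to $\mathfrak l_x\cap\mathfrak b_L$, so by (7)
$$h\in\mathfrak l_x^\perp+\mathfrak n_L\subseteq\mathfrak l_x+\mathfrak n_L.$$
Hence $h\in\mathfrak t_0$. So the weights vanishing on $\mathfrak t_0$ form an isotropic subspace of $\mathfrak t^*$.

For the listed algebras, $0$ is not a weight of $V$. Inspection of the root systems shows that the roots in an isotropic subspace are $W$-conjugate to a subset of $\{\pm\beta_i\}$. Thus $Z^{T_0}\subseteq w\mathfrak f_1$ for some $w\in W$.

Generic $U_L$-orbits meet $Z^{T_0}$, so the domain $A_Z$ embeds in $\mathbb C[\Sigma']$ for some component $\Sigma'$ of $Z^{T_0}$. This gives
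$$A_Z\hookrightarrow\mathbb C[\Sigma'],\qquad\Sigma'\subseteq w\Sigma\ \text{ for a component }\Sigma\text{ of }\mathcal V_{\mathfrak f}(M).\tag{8}$$
Hence $\dim A_Z\le\dim\Sigma$ and $\varepsilon(A_Z)\le\varepsilon(\mathbb C[\Sigma])$. By Theorem B, this proves the upper bounds.

No even root is isotropic, so none lies in the span of the $\beta_i$. Some cocharacter with centralizer $T$ therefore fixes $\mathfrak f_1$ pointwise. Proposition 5.3 with $L=T$, applied to each $\Sigma$, and Lemma 5.1 give the lower bounds. ∎

**Proof of Corollary D.** We use two known results. The variety $X_S=\{x\in\operatorname{supp}S:x^2=0\}$ consists of elements of rank at most $k$ [DS]. Also $\dim\mathcal V_{(\mathfrak g,\mathfrak g_0)}(S)=k$ [Ku].

Let $\Sigma$ be a component of $\mathcal V_{\mathfrak f}(S)$ whose generic point involves $j$ of the pairs $\pm\beta_i$. Under $T\times\mathbb C^\times$, this point degenerates to a square-zero element of rank $j$. Hence $j\le k$. Moreover
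$$\dim\Sigma\le2j,\qquad\dim\mathbb C[\Sigma]^T\le\dim\Sigma-j.$$

By (8), an element $f\in R^G$ vanishing on $\mathcal V_{\mathfrak f}(S)$ vanishes on $\operatorname{supp}S$. By Proposition 3.3 and Lemma 2.1, a power of $f$ then annihilates $\mathrm{id}_S\in\operatorname{Ext}^\bullet(S,S)$. Therefore
$$k=\dim\mathcal V_{(\mathfrak g,\mathfrak g_0)}(S)\le\max_\Sigma\dim\mathbb C[\Sigma]^T.$$
It follows that some $\Sigma$ has $j=k$ and dimension $2k$.

The number of positive even roots not orthogonal to all of $j$ given $\beta_i$ is $j(m+2n-2j-1)$. This is nondecreasing for $0\le j\le r$. Theorem C now gives $z(S)=2k$ and $c(S)=k(m+2n-2k+1)$.

Finally, $X_S$ contains an element of rank $k$. A square-zero element of rank $j$ is given by isotropic $j$-planes in $\mathbb C^m$ and $\mathbb C^{2n}$ together with an invertible $j\times j$ matrix. Its orbit has dimension $j(m+2n-2j)$. So $\dim X_S=k(m+2n-2k)$, and both formulas in (1) follow. ∎
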